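\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{framed}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Z}{\mathbb{Z}}

\title{Partially dynamic $(1-\eps)$-approximate matroid intersection,\\ and a lower bound for the fully dynamic problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In dynamic matroid intersection, two matroids are given by independence oracles, elements of their common ground set are inserted or deleted, and the task is to maintain a common independent set of nearly maximum weight. The problem contains dynamic bipartite matching. To our knowledge, no algorithm with polylogarithmically many queries per update was known to beat the ratio $\frac12$, even for insertions alone.

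We determine which kinds of updates allow a $(1-\eps)$-approximation at polylogarithmic cost. For \emph{insertions} we give a deterministic algorithm with $O(\eps^{-5}\log^2(1/\eps))$ amortized queries. It handles arbitrary weights, and its cost does not depend on the number $n$ of elements, the rank or the weights. For \emph{deletions} we give a deterministic algorithm for the cardinality problem with $\poly(\log n,1/\eps)$ amortized queries. For \emph{both together} we prove unconditionally that even a randomized $(\frac23+\eps)$-approximation needs $n^{\Omega(1/\log\log n)}$ amortized queries.

Both algorithms build on the weighted edge-degree constrained subgraph, as used for incremental matching in [Blikstad--Kiss 2023]. We replace the degree of a vertex by a height in a stack of independent sets, and we replace the removal of overfull edges by a steady decay of prices.
\end{abstract}

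\section{Introduction.}

Matroid intersection asks for a heaviest set that is independent in two given matroids. Bipartite matchings, branchings, rainbow forests and packings of spanning trees are special cases. Edmonds \cite{Edm70} solved the problem in polynomial time, and the usual measure of efficiency has since been the number of independence queries \cite{Cun86}. For $(1-\eps)$-approximations this number is now nearly linear. After work of Chekuri--Quanrud \cite{CQ16} and Quanrud \cite{Qua24}, Blikstad--Tu \cite{BT25} gave a randomized nearly linear algorithm for the cardinality problem, and Dudeja--Grilnberger \cite{DG26} reduced the weighted problem to it. Very recently Huang--Kobayashi \cite{HK26} and Terao \cite{Ter26} obtained deterministic algorithms. The latter handles weights with $O(n\eps^{-2}\log^2 n)$ queries.

\subparagraph{Dynamic Model.}
We consider two fixed matroids $M_1,M_2$ and a changing set $E$ of available elements. After each update the algorithm must hold a common independent set $S\subseteq E$. It is $\alpha$-approximate if $w(S)\ge\alpha\mu$ at all times, where $\mu$ is the current optimum. Updates are \emph{incremental} if they are all insertions, \emph{decremental} if they are all deletions, and \emph{fully dynamic} otherwise. The cost is the amortized number of independence queries. In the decremental case we amortize over the $n$ initial elements.

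\subparagraph{Partially Dynamic Matching.}
For bipartite matching, a $(1-\eps)$-approximation can be maintained in polylogarithmic time under insertions \cite{Gup14} and under deletions \cite{BPS20,JJST22}. Under insertions the update time can be made constant \cite{GLSSS19}, and Blikstad--Kiss \cite{BK23} brought it down to $\poly(1/\eps)$. Chen \cite{Che26} recently obtained a $\poly(\log n,1/\eps)$ incremental algorithm for weighted matching in general graphs. Packing and covering LPs also have partially dynamic algorithms \cite{BKS23}, but these need the constraints listed explicitly, and a matroid polytope may have exponentially many.

\subparagraph{Dynamic Matroid Problems.}
Much less is known for two general matroids. Under insertions, the greedy algorithm is $\frac12$-approximate for unit weights, and Garg--Jordan--Svensson \cite{GJS21} obtain $\frac12-\eps$ for general weights in one streaming pass. The density-constrained subsets of Huang--Sellier \cite{HS24} give $\frac23-\eps$ in one-way communication and in random-order streams. Buchbinder et al.\ \cite{BGHKS24} bound the recourse, but not the queries, when one matroid is a partition matroid whose parts arrive online. Dynamic submodular maximization has been studied over a single matroid \cite{CP22,BGHJM26}.

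For the ratio $1-\eps$, the only approach we know is to rerun a static algorithm every $\eps\mu$ updates. With unit weights and constant $\eps$ this costs $\tilde O(n/\mu)$ queries per update, which is $\tilde O(\sqrt n)$ when $\mu=\sqrt n$.

\begin{framed}
\noindent\textbf{Question 1:} Under insertions alone, or deletions alone, is $(1-\eps)$-approximate matroid intersection possible with polylogarithmically many queries per update? Can the number be independent of $n$?
\end{framed}

Under fully dynamic updates, the corresponding question is a central open problem already for matching \cite{GP13,BG24}. For matroids one can hope for an unconditional answer, since the input is behind an oracle.

\begin{framed}
\noindent\textbf{Question 2:} Do polylogarithmically many queries still suffice when insertions and deletions are mixed?
\end{framed}

\subsection{Our Contribution}

The answer to Question 1 is yes. For insertions we get a constant number of queries, with arbitrary weights.

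\begin{theorem}\label{thm:inc}
For every $\eps\in(0,\frac12)$ there is a deterministic algorithm that maintains a $(1-\eps)$-approximate maximum weight common independent set under element insertions. It makes $O(n\eps^{-5}\log^2(1/\eps))$ independence queries during the first $n$ insertions.
\end{theorem}

The algorithm needs no advance knowledge of $n$, the ranks or the weights. For deletions we treat unit weights and lose logarithmic factors.

\begin{theorem}\label{thm:dec}
For every $\eps\in(0,\frac12)$ there is a deterministic algorithm that maintains a $(1-\eps)$-approximate maximum cardinality common independent set under deletions from an initial set of $n$ elements. It makes $O(n\eps^{-8}\log^8 n)$ independence queries in total.
\end{theorem}

Both algorithms work against an adaptive adversary, and they query only elements that are currently available. The answer to Question 2 is no.

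\begin{theorem}\label{thm:lb}
For every constant $\eps\in(0,\frac13)$ there is $c>0$ such that the following holds for infinitely many $n$. Suppose a randomized algorithm maintains a common independent set of expected size at least $(\frac23+\eps)\mu$ under insertions and deletions. Then on some instance with $n$ elements it makes at least $n^{c/\log\log n}$ expected queries per update, amortized. This holds for transversal matroids, for a fixed update sequence, and even if rank queries are allowed.
\end{theorem}

Theorem~\ref{thm:lb} says nothing about ratios of $\frac23$ or less. It also does not apply to matchings, where the whole input is visible and only computation is at issue.

\subsection{Our Techniques}

A weighted edge-degree constrained subgraph (EDCS) \cite{BS15} is a multiset $H$ of edges in which no edge of the graph has a small degree sum (is \emph{underfull}) and no edge of $H$ has a large one (is \emph{overfull}). Our starting point is the way Blikstad--Kiss \cite{BK23} use it. They add copies of underfull edges greedily, read a fractional vertex cover off the degrees, and stop examining parts of the graph that have been examined too often.

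A matroid has no degrees. However, the degree of a vertex is the number of rank-one sets needed to hold its edges. This suggests stacking copies of elements into independent sets, as in the forest decompositions of \cite{NI92}.

\begin{framed}
\begin{definition}[Layering]\label{def:layer}
A \emph{layering} of thickness $K\in\mathbb N$ consists of initially empty \emph{layers} $I_{i,j}$, for $i\in\{1,2\}$ and $j\in\Z$, with $I_{i,j}$ independent in $M_i$. It evolves in rounds $t=1,2,\dots$. In round $t$, height $j$ has \emph{price}
\[c_t(j)=(1+\eps)^{j/K-t}.\]
The \emph{height} $h_i(e)$ of an element $e$ is the least $j$ such that $c_t(j)\ge\eps w(e)$ and $I_{i,j}$ does not span $e$. We call $e$ \emph{underfull} if
\[c_t(h_1(e))+c_t(h_2(e))\le w(e).\]
The only change allowed is to \emph{add a copy} of an underfull element $e$, which puts $e$ into both $I_{1,h_1(e)}$ and $I_{2,h_2(e)}$.
\end{definition}
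\end{framed}

If nothing is underfull, then the spans of the layers form a fractional cover, just as the degrees do in an EDCS. The obstacle is the other half of the EDCS rule. Removing an overfull edge affects only its neighbours. Removing an element from a layer can change the height of any element, and the oracle does not tell us which.

We therefore never remove a single copy. When the cover becomes too expensive we start a new round, which lowers all prices, and we scan the elements again. The prices are exponential, as in packing algorithms \cite{GK07}. The key fact is that each copy pays, out of its own weight, for everything it will ever contribute to a cover. So if the cover is too expensive for $\poly(1/\eps)$ rounds, then the copies contain a better solution, and an auction in the style of \cite{BT25} extracts it. Solving a sparse instance while treating the remaining elements coarsely is also the pattern of \cite{Qua24,Che26}. Finally, we discard an element once the solution has grown by a factor $1/\eps$ since its arrival. This plays the role of the ignored vertices of \cite{BK23}, and it removes all dependence on $n$.

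\subparagraph{Deletions.}
Here we use a thick layering and limit the number of copies of each element. The limits are doubled when necessary, following the congestion balancing of \cite{BPS20}. We round the layering by halving it repeatedly and rebuilding the halves lazily, as \cite{BKSW24} do for fractional matchings. In our case each halving step is itself a matroid intersection problem.

\subparagraph{Mixed Updates.}
The lower bound uses the nearly orthogonal directions behind the Ruzsa--Szemer\'edi graphs of \cite{FLNRRS02,GKK12}. An edge follows only one such direction, but an element of a transversal matroid can follow many, each switched on by its own hidden bit. A small batch of updates then poses a fresh set disjointness instance on a large set of old elements. Communication complexity was used for static matroid intersection by Harvey \cite{Har08}, and batches that point to a hidden part of the input appear in \cite{CP22}.

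\section{Preliminaries.}

\subparagraph{Matroid Notation.}
We write $\rk_i$ for the rank function of $M_i$. A set $I$ \emph{spans} $e$ in $M_i$ if $\rk_i(I+e)=\rk_i(I)$. For independent $I$ this takes at most one query to test. Such an $I$ spans at most $|I|$ elements of any independent set. Our algorithms discard loops of either matroid, at two queries per element. Weights are positive, and $\mu(X)$ is the maximum weight of a common independent subset of $X$. Note that $\mu(X\cup Y)\le\mu(X)+\mu(Y)$.

\begin{theorem}[Weight splitting \cite{Edm70,Fra81}]\label{thm:split}
For every set $X$ there are $w_1,w_2:X\to\mathbb R_{\ge0}$ with $w_1+w_2=w$ and $\mu(X)=m_1+m_2$, where
\[m_i=\max\{w_i(I): I\subseteq X\text{ independent in }M_i\}=\int_0^\infty\rk_i(\{e\in X:w_i(e)>\theta\})\,d\theta.\]
\end{theorem}

We regard copies of one element as parallel in both matroids. For a set $H$ of copies, $|H|$ and $w(H)$ count every copy. A \emph{$\beta$-packing} is a set $H$ of copies together with, for each $i$, a partition of $H$ into $\beta$ sets that are independent in $M_i$ (possibly empty). Summing $w_i$ over the parts of the $i$-th partition shows that a $\beta$-packing satisfies
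\begin{equation}\label{eq:pack}
w(H)\le\beta\,\mu(H).
\end{equation}

Our static subroutine is a weighted form of the auction of Blikstad--Tu \cite{BT25}; see also \cite{Ter26}. We prove the form we need in Appendix~\ref{app}.

\begin{lemma}\label{lem:auction}
Given a set $X$, a number $\Delta>0$ and $\delta$ with $1/\delta\in\mathbb N$, one can deterministically find a common independent set $S\subseteq X$ with $(1+\delta)w(S)+\Delta\ge\mu(X)$. This takes $O\big(|X|(1+w(X)/(\delta\Delta))\big)$ queries, each asking whether an independent set spans an element.
\end{lemma}

\subparagraph{Parameters.}
In Sections~\ref{sec:inc} and~\ref{sec:dec} we assume that $1/\eps$ is an integer and at least $100$. We prove ratios $1-O(\eps)$, and the theorems follow by rescaling $\eps$. Put
\[L=\lceil\log_{1+\eps}(1/\eps)\rceil,\qquad B=\text{the least power of two that is at least }3L/\eps,\qquad T=B-3L.\]
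Then $T\ge(1-\eps)B$ and $B=O(\eps^{-2}\log(1/\eps))$. Every layering runs for at most $T$ rounds.

\section{Incremental Approximate Matroid Intersection.}\label{sec:inc}

We first prove three facts about layerings and then turn them into an algorithm.

\subsection{Layerings \& Fractional Covers.}

Let $H$ be the set of copies added so far. In round $t$, give each layer of height $j$ the coefficient $y_t(j)=c_t(j)-c_t(j-1)$, and define the \emph{cover cost}
\[D=\sum_{i\in\{1,2\}}\sum_{j\in\Z}y_t(j)\,|I_{i,j}|.\]
Heights only increase within a round. Hence an element that is not underfull stays so until the round ends.

\begin{lemma}\label{lem:cover}
If $O$ is a common independent set with no underfull element, then $(1-3\eps)w(O)\le D$.
\end{lemma}
\begin{proof}
Fix $e\in O$, and let $a$ be the least $j$ with $c_t(j)\ge\eps w(e)$. The layers $I_{i,j}$ with $a\le j<h_i(e)$ all span $e$. Their coefficients add up to
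\[c_t(h_i(e)-1)-c_t(a-1)\ge\frac{c_t(h_i(e))}{1+\eps}-\eps w(e).\]
Since $e$ is not underfull, the sum over both values of $i$ is at least $w(e)/(1+\eps)-2\eps w(e)\ge(1-3\eps)w(e)$. Now sum over $e\in O$, and use that $I_{i,j}$ spans at most $|I_{i,j}|$ elements of $O$.
\end{proof}

\begin{lemma}\label{lem:pay}
Let $D_t$ be the cover cost at the end of round $t$. After $T$ rounds,
\[\sum_{t=1}^T D_t\le(1+\eps)\,w(H)/K.\]
\end{lemma}
\begin{proof}
We have $y_t(j)=c_t(j)\big(1-(1+\eps)^{-1/K}\big)\le\eps c_t(j)/K$. So a copy placed at height $j$ in round $s$ contributes, through that layer, at most
\[\sum_{t\ge s}\frac{\eps}{K}\,c_s(j)(1+\eps)^{s-t}=\frac{1+\eps}{K}\,c_s(j).\]
A copy of $e$ is added only when the prices of its two heights sum to at most $w(e)$.
\end{proof}

\begin{lemma}\label{lem:sparse}
At all times $(1-2\eps)\,w(H)\le BK\,\mu(H)$. If all weights are $1$, then $H$ is a $BK$-packing.
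\end{lemma}
\begin{proof}
A copy of $e$ placed at height $j$ in round $t\le T$ has $\eps w(e)\le c_t(j)\le w(e)$. Therefore
\begin{equation}\label{eq:range}
\eps w(e)\le(1+\eps)^{j/K}\le(1+\eps)^Tw(e).
\end{equation}
For a fixed weight this allows at most $K(T+L)+1\le BK$ heights, which proves the second statement.

For the first, apply Theorem~\ref{thm:split} to the elements that have a copy in $H$. Fix $i$ and $\theta>0$, and let $N_i(\theta)$ count the copies of elements $e$ with $\eps w(e)\le\theta<w_i(e)$. Such elements have $\theta<w(e)\le\theta/\eps$. By \eqref{eq:range}, their copies occupy at most $K(T+2L)+1\le BK$ layers of $M_i$. Each layer is independent, so
\[N_i(\theta)\le BK\cdot\rk_i(\{e:w_i(e)>\theta\}).\]
Integrate over $\theta$ and add the inequalities for $i=1,2$. The right side becomes $BK\mu(H)$. On the left, each copy of $e$ contributes at least $\sum_i(w_i(e)-\eps w(e))=(1-2\eps)w(e)$.
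\end{proof}

\subsection{Maintaining an Integral Solution.}

\subparagraph{Overview.}
Algorithm~\ref{alg:inc} works in \emph{epochs}. During an epoch the solution $S$ is fixed, and we keep a layering of thickness $K=1$ on a set $A$ of \emph{live} elements. No live element is underfull when the loop condition in \textsc{Insert} is tested. So a small cover cost certifies that $S$ is still good. A large cover cost ends the round, and after $T$ rounds we replace $S$. An element much heavier than $S$ is handled separately, which keeps $w(S)$ within a constant factor of $\mu$ in the middle of an update.

\begin{algorithm}[!ht]
\caption{Incremental Weighted Matroid Intersection}\label{alg:inc}
\DontPrintSemicolon
\SetKwProg{Fn}{function}{}{}
\tcp{Initially $S=A=\emptyset$. Loops are discarded on arrival.}
\Fn{\textsc{Insert}$(e)$}{
  Add $e$ to $A$\;
  \lIf{$w(e)\ge2w(S)$}{$S\gets\{e\}$, $\sigma(e)\gets w(S)$, \textsc{NewEpoch}$()$}
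  \lElse{$\sigma(e)\gets w(S)$, \textsc{Fill}$(e)$}
  \While{$D>(1+10\eps)w(S)$}{
    \eIf{$t<T$}{
      $t\gets t+1$, and \textsc{Fill}$(f)$ for every $f\in A$\;
    }{
      $S\gets$ Lemma~\ref{lem:auction} on the elements of $H$, with $\delta=\eps$ and $\Delta=\eps w(S)$\;
      \textsc{NewEpoch}$()$\;
    }
  }
}
\BlankLine
\Fn{\textsc{NewEpoch}$()$}{
  Remove from $A$ every $f$ with $\sigma(f)\le\eps w(S)$\;
  Empty all layers, set $t\gets1$, and \textsc{Fill}$(f)$ for every $f\in A$\;
}
\BlankLine
\Fn{\textsc{Fill}$(e)$}{
  \lWhile{$e$ is underfull}{add a copy of $e$}
}
\end{algorithm}

\begin{claim}\label{clm:grow}
Every new epoch increases $w(S)$ by a factor of at least $1+\eps$.
\end{claim}
\begin{proof}
This is clear if the epoch is started by a heavy element. Otherwise let $\lambda$ be the old value of $w(S)$. Each of the $T$ rounds ended with $D_t>(1+10\eps)\lambda$. By Lemmas~\ref{lem:pay} and~\ref{lem:sparse},
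\[\mu(H)\ge\frac{1-2\eps}{1+\eps}\cdot\frac TB\,(1+10\eps)\lambda\ge(1-4\eps)(1+10\eps)\lambda\ge(1+5\eps)\lambda.\]
Lemma~\ref{lem:auction} thus returns a set of weight at least $(1+4\eps)\lambda/(1+\eps)\ge(1+\eps)\lambda$.
\end{proof}

In particular $w(S)$ never decreases, and every call to \textsc{Insert} terminates.

\subparagraph{Approximation Guarantee.}
We show by induction that $\mu\le(1+18\eps)w(S)$ after every insertion. Before $e$ arrives we then have $\mu\le2w(S)$, and $e$ raises $\mu$ by at most $w(e)$. In both branches of \textsc{Insert} it follows that
\begin{equation}\label{eq:four}
\mu\le4\sigma(e)\le4w(S)\qquad\text{throughout the insertion of }e.
\end{equation}
When the loop ends, Lemma~\ref{lem:cover} gives
\[\mu(A)\le\frac{1+10\eps}{1-3\eps}\,w(S)\le(1+14\eps)w(S).\]
Let $R$ be the set of elements removed from $A$. If $R\ne\emptyset$, let $f$ be its most recently inserted member. All of $R$ was available when $f$ arrived. So \eqref{eq:four} gives $\mu(R)\le4\sigma(f)\le4\eps w(S)$. Hence $\mu\le\mu(A)+\mu(R)\le(1+18\eps)w(S)$.

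\subparagraph{Query Complexity.}
We bound the number of queries per live element in one epoch.
\begin{itemize}
\item To test whether $e$ is underfull, we scan the layers of each matroid upwards from price $\eps w(e)$. We stop at the first layer that does not span $e$, or when the price exceeds $w(e)$. By \eqref{eq:range}, at most $B$ layers per matroid are ever examined for $e$. Layers only grow, so an answer ``spanned'' is remembered and never asked for again.
\item Each test has at most two answers ``not spanned''. A test either adds a copy of $e$ or ends a call to \textsc{Fill}$(e)$. So there are at most $B+T$ tests, and filling costs $O(B)$ queries per live element.
\item The auction runs at most once, on a subset of $A$. By Lemma~\ref{lem:sparse} and \eqref{eq:four}, this subset has weight at most $w(H)\le2B\mu\le8Bw(S)$. So the auction costs $O(B/\eps^2)$ queries per live element.
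\end{itemize}
By Claim~\ref{clm:grow}, an element is live in at most $L$ epochs. It is therefore charged $O(LB/\eps^2)=O(\eps^{-5}\log^2(1/\eps))$ queries in all. This proves Theorem~\ref{thm:inc}.

\begin{remark}
Apart from the loop tests, every query of Algorithm~\ref{alg:inc} concerns a set that only grows until it is discarded. For graphic matroids each query is therefore a union--find operation.
\end{remark}

\section{Element Deletions.}\label{sec:dec}

In this section all weights are $1$. We first show how to round a packing while it loses copies. We then show that few packings are needed over the whole deletion sequence.

\subsection{Rounding a Packing.}

\begin{lemma}\label{lem:round}
Let $H$ be a $2^d$-packing, with $d\ge1$, that undergoes deletions of copies. One can deterministically maintain a common independent set of size at least $(1-\eps)|H|/2^d$ among the surviving copies. The total number of queries is $O(md^5/\eps^3)$, where $m$ is the initial size of $H$.
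\end{lemma}
\begin{proof}
Let $\delta=\eps/(3d)$. We first describe how to \emph{halve} a $2\gamma$-packing $J$. For each $i$, group the parts of the $i$-th partition into $\gamma$ pairs. Let $M_i'$ be the direct sum, over these pairs, of $M_i$ restricted to the union of the pair.

With respect to $M_1'$ and $M_2'$, the set $J$ is a $2$-packing. By \eqref{eq:pack} these matroids have a common independent set of size at least $|J|/2$. Lemma~\ref{lem:auction} with $\Delta=\delta|J|/2$ finds one, $J'$, of size at least $(1-2\delta)|J|/2$. Each of its span tests concerns one summand, so halving takes $O(|J|/\delta^2)$ queries. By the definition of $M_i'$, the set $J'$ is a $\gamma$-packing with respect to $M_1$ and $M_2$.

Now keep packings $H=H_0\supseteq H_1\supseteq\dots\supseteq H_d$, where $H_k$ is built by halving $H_{k-1}$. Then $H_d$ is a $1$-packing, and this is our output. A deleted copy is removed from every level. If some level $k\ge1$ has lost more than a $\delta$ fraction of its copies since it was last built, we take the least such $k$ and rebuild levels $k,\dots,d$.

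Level $k-1$ has only shrunk since level $k$ was last built. So after each update
\[|H_k|\ge(1-\delta)(1-2\delta)|H_{k-1}|/2\ge(1-3\delta)|H_{k-1}|/2.\]
Hence $|H_d|\ge(1-3\delta)^d|H|/2^d\ge(1-\eps)|H|/2^d$.

The first construction costs $O(dm/\delta^2)$ queries. A rebuild from level $k$ costs $O(d|H_{k-1}|/\delta^2)$. It happens only after level $k$ has lost at least $\delta|H_{k-1}|/4$ copies, so we charge each of them $O(d/\delta^3)$. A copy is deleted once and is charged at most once per level. The total is $O(md^2/\delta^3)=O(md^5/\eps^3)$.
\end{proof}

\subsection{Layerings with Quotas.}

\subparagraph{Overview.}
The algorithm works in \emph{stages}. Each stage has a guess $\lambda$ with $\mu\le\lambda/(1-\eps)$, and the first has $\lambda=n$. In a stage, let $K$ be the least power of two that is at least $n/\lambda$, and write $\beta=BK=2^d$. Every element starts the stage with \emph{quota} $q(e)=1$. The stage repeats the following \emph{run}.
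\begin{enumerate}
\item Build a new layering of thickness $K$ in $T$ rounds. In each round go through the available elements, and add copies of $e$ while $e$ is underfull and has fewer than $q(e)$ copies in $H$. Let $Z$ be the set of elements that end with $q(e)$ copies. By Lemma~\ref{lem:sparse}, $H$ is a $\beta$-packing.
\item If $|H|\ge(1-6\eps)\beta\lambda$, the run \emph{succeeds}. Process deletions with Lemma~\ref{lem:round}, removing all copies of each deleted element. End the run once more than $\eps\beta\lambda$ copies have been removed.
\item Otherwise the run \emph{fails}. Double the quota of every element of $Z$.
\end{enumerate}
The stage ends after $(d+1)/\eps$ failures. If $\lambda\le1$, we output $\emptyset$ from then on. Otherwise the next stage has guess $(1-\eps)\lambda$.

\begin{claim}\label{clm:stage}
When a stage ends, $\mu<\lambda$.
\end{claim}
\begin{proof}
Suppose a common independent set $O$ with $|O|\ge\lambda$ is still available. Then it was available in every run of the stage. In any run, no element of $O\setminus Z$ is underfull at the end of any round. Lemmas~\ref{lem:cover} and~\ref{lem:pay} give
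\[\frac{|H|}{\beta}\ge\frac{1-3\eps}{1+\eps}\cdot\frac TB\,|O\setminus Z|\ge(1-5\eps)|O\setminus Z|.\]
So a failed run has $|O\setminus Z|<(1-\eps)\lambda$, and it doubles more than $\eps|O|$ quotas in $O$. The stage therefore makes more than $(d+1)|O|$ doublings in $O$. But an element has at most $\beta=2^d$ copies, so its quota is doubled at most $d+1$ times. This is a contradiction.
\end{proof}

\begin{claim}\label{clm:runs}
A stage has $O(d/\eps^2)$ runs.
\end{claim}
\begin{proof}
The quotas initially sum to at most $n\le\beta\lambda$. A failure adds $\sum_{e\in Z}q(e)\le|H|<\beta\lambda$ to this sum. So the total quota ever handed out in the stage is $O(d\beta\lambda/\eps)$. A successful run ends only after elements of total quota more than $\eps\beta\lambda$ have been deleted. Hence there are $O(d/\eps^2)$ successes, besides the $O(d/\eps)$ failures.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
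Claim~\ref{clm:stage} shows that $\mu\le\lambda/(1-\eps)$ in every stage, and that $\mu=0$ after the last one. During a successful run the output has size at least $(1-\eps)(1-7\eps)\lambda\ge(1-9\eps)\mu$.

For the query bound we may assume $\eps=\Omega(1/n)$, because a ratio above $1-1/n$ already forces an exact solution. Then $d=O(\log n)$ and $B=O(\eps^{-2}\log n)$. By \eqref{eq:pack}, every run has $|H|\le\beta\mu=O(Bn)$.

Heights can be found by binary search. Indeed, suppose $c_t(j)\ge\eps$ in the current round. Prices only fall, so the same held in all earlier rounds. Each element of $I_{i,j+1}$ was therefore spanned by $I_{i,j}$ when it was added. Thus the spans of the relevant layers are nested, and a height costs $O(d)$ queries.

Building a layering takes $O((nT+|H|)d)$ queries, and rounding it takes $O(Bnd^5/\eps^3)$. There are $O(\eps^{-1}\log n)$ stages. With Claim~\ref{clm:runs}, the total is $O(n\eps^{-8}\log^8n)$.
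\end{proof}

\section{Lower Bound for Fully Dynamic Updates.}

We prove Theorem~\ref{thm:lb} by a reduction from the following problem.

\begin{theorem}[Set disjointness \cite{KS92,Raz92}]\label{thm:disj}
Suppose Alice and Bob hold subsets of $[N]$ that share at most one member. Any public-coin protocol that decides whether the sets intersect, with error at most $\frac13$, uses $\Omega(N)$ bits.
\end{theorem}

In this section, hidden constants may depend on $\eps$. Let $s=\lceil4/\eps\rceil$ and $P=2s+1$. For a large integer $m$, put $\ell=\lfloor e^{m/(4P^2)}\rfloor$.

\subparagraph{Points and Phases.}
Fix $u_1,\dots,u_\ell\in\{\pm1\}^m$ with $|\langle u_j,u_{j'}\rangle|\le m/P$ for all $j\ne j'$. Such vectors exist by a union bound, since a random pair violates the inequality with probability at most $2e^{-m/(2P^2)}$.

Let $V=(\Z_{Pm})^m$ be the set of \emph{points}, and let $k=|V|/P$. The \emph{$j$-th phase} of a point $v$ is
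\[\phi_j(v)=\Big\lfloor\frac{\langle u_j,v\rangle\bmod Pm}{m}\Big\rfloor\in\Z_P.\]
We represent $\Z_P$ by $\{-s,\dots,s\}$. The map $v\mapsto\langle u_j,v\rangle$ is a homomorphism onto $\Z_{Pm}$, so $\phi_j$ takes each value at exactly $k$ points. For integers $|a|<P$ and $j'\ne j$,
\begin{equation}\label{eq:phase}
\phi_j(v+au_j)=\phi_j(v)+a,\qquad\phi_j(v+au_{j'})\in\phi_j(v)+\{-1,0,1\}.
\end{equation}
Let $W=\{2,\dots,s-1\}$, and define
\[F_{1,j}=\{z\in V:\phi_j(z)\notin W\},\qquad F_{2,j}=\{z\in V:-\phi_j(z)\notin W\}.\]
Each of these sets has $(s+3)k$ points.

\subparagraph{The Matroids.}
Each element $e$ gets two neighbourhoods $\Gamma_1(e)$ and $\Gamma_2(e)$. A set of elements is independent in $M_i$ if its neighbourhoods $\Gamma_i$ have distinct representatives.

The \emph{permanent} elements are the triples $e=(v,a,b)\in V\times W\times[\ell]$. Let $U$ be the set of pairs $(e,j)$ with $e=(v,a,b)$ and $\phi_j(v)=0$. Grouping these pairs by $(v,a,j)$ divides $U$ into $g=(s-2)k\ell$ \emph{blocks} of size $\ell$. Given $X,Y\subseteq U$, we set
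\[\Gamma_1(e)=\{v+au_j:(e,j)\in X\},\qquad\Gamma_2(e)=\{v-au_j:(e,j)\in Y\}.\]
For each $j\in[\ell]$ there is also a \emph{batch} of $2(s+3)k$ elements. It has one element for each $i\in\{1,2\}$ and $z\in F_{i,j}$. That element has $\Gamma_i=\{z\}$, while its other neighbourhood is a new point outside $V$ that no other element uses. Note that $M_1$ depends only on $X$, and $M_2$ only on $Y$.

\subparagraph{The Updates.}
First insert all permanent elements. Then, for $j=1,\dots,\ell$, insert batch $j$, let $S_j$ be the algorithm's solution, and delete the batch. Both the number $n$ of elements and the number of updates are $\Theta(g)$.

Call a permanent element $e$ \emph{special for $j$} if $(e,j)\in X\cap Y$. Let $g_j$ be the number of blocks $(v,a,j)$ that meet $X\cap Y$.

\begin{claim}\label{clm:opt}
While batch $j$ is available, $\mu\ge2(s+3)k+g_j$.
\end{claim}
\begin{proof}
Take the whole batch, and one special element from each of the $g_j$ blocks. In $M_1$, represent the special element $(v,a,b)$ by $v+au_j$. This point has $j$-th phase $a\in W$, so it is outside $F_{1,j}$ and is not used by the batch. It also determines $a$ and then $v$, so these representatives are distinct. In $M_2$, use $v-au_j$ in the same way.
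\end{proof}

\begin{claim}\label{clm:easy}
At most $2(s+3)k$ elements of $S_j$ are not special for $j$.
\end{claim}
\begin{proof}
We show that every available element $e$ that is not special for $j$ has $\Gamma_i(e)\subseteq F_{i,j}$ for some $i$. The claim then follows, because a set independent in $M_i$ contains at most $|F_{i,j}|$ elements with this property.

For batch elements the property holds by definition. Let $e=(v,a,b)$ be permanent, and let $p=\phi_j(v)$. Either $p\le0$ and $(e,j)\notin X$, or $p\ge0$ and $(e,j)\notin Y$. In the first case, \eqref{eq:phase} shows that all points of $\Gamma_1(e)$ have $j$-th phase in $\{p-1,p,p+1\}\subseteq\{-s-1,\dots,1\}$. This range avoids $W$ modulo $P$, so $\Gamma_1(e)\subseteq F_{1,j}$. In the second case, $\Gamma_2(e)\subseteq F_{2,j}$ by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Suppose that on all these instances the algorithm makes at most $q$ expected queries per update. Let $C=\lceil\ln(1/\eps)\rceil$ and $R=Cg$. For large $m$ we have $R\le g\ell/2$.

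Alice and Bob receive a disjointness instance on $N=g\ell-R+1$ coordinates. They append $R-1$ dummy coordinates that belong to both sets. They then map all coordinates to $U$ by a uniformly random public bijection, which gives $X$ and $Y$. Both simulate the algorithm with public coins. Alice announces the answers to queries about $M_1$, and Bob those about $M_2$.

Afterwards, for every $j$ and every permanent $e\in S_j$, Alice tells Bob whether $(e,j)\in X$. This takes at most $\ell|V|=O(g)$ bits. Bob reports an intersection if one of these pairs lies in $X\cap Y$ and is not a dummy. He never does so for disjoint inputs.

Suppose the inputs intersect. Then $X\cap Y$ is a uniformly random $R$-subset of $U$. It misses a given block with probability at most $(1-1/g)^R\le e^{-C}\le\eps$. So $\mathbb E[\sum_jg_j]\ge(1-\eps)g$. Let $Q$ be the number of pairs $(e,j)\in X\cap Y$ with $e\in S_j$. By Claims~\ref{clm:opt} and~\ref{clm:easy},
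\begin{align*}
\mathbb E[Q]&\ge\big(\tfrac23+\eps\big)\big(2(s+3)k\ell+(1-\eps)g\big)-2(s+3)k\ell\\
&\ge k\ell\big(\tfrac23(s-2)-\tfrac23(s+3)+2\eps(s+3)\big)\\
&\ge\eps sk\ell\ \ge\ \eps g.
\end{align*}
Here we used $(\frac23+\eps)(1-\eps)\ge\frac23$ and $\eps s\ge4$.

Conditioned on $X$, $Y$ and the algorithm's coins, the true intersection is uniform among the $R$ members of $X\cap Y$. So Bob finds it with probability $\mathbb E[Q]/R\ge\eps/C$.

Repeat the protocol $O(C/\eps)$ times, and abort if the communication exceeds a large constant times its expected bound. The result has error at most $\frac13$ and uses $O((q+1)g)$ bits. Since $N\ge g\ell/2$, Theorem~\ref{thm:disj} gives $q=\Omega(\ell)$. A rank query takes $O(\log n)$ bits to answer, so with rank queries we get $q=\Omega(\ell/\log n)$.

Finally, $\log n=\Theta(m\log m)$ and $\log\ell=\Theta(m)$. Hence $\ell/\log n=n^{\Omega(1/\log\log n)}$.
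\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BGHJM26} K.~Banihashem, S.~Goudarzi, M.~Hajiaghayi, P.~Jabbarzade, M.~Monemizadeh. From linear to polylogarithmic: dynamic submodular maximization over matroids. arXiv:2610.35131, 2026.
\bibitem{BG24} S.~Behnezhad, A.~Ghafari. Fully dynamic matching and ordered Ruzsa--Szemer\'edi graphs. FOCS 2024.
\bibitem{BPS20} A.~Bernstein, M.~Probst Gutenberg, T.~Saranurak. Deterministic decremental reachability, SCC, and shortest paths via directed expanders and congestion balancing. FOCS 2020.
\bibitem{BS15} A.~Bernstein, C.~Stein. Fully dynamic matching in bipartite graphs. ICALP 2015.
\bibitem{BKS23} S.~Bhattacharya, P.~Kiss, T.~Saranurak. Dynamic algorithms for packing-covering LPs via multiplicative weight updates. SODA 2023.
\bibitem{BKSW24} S.~Bhattacharya, P.~Kiss, A.~Sidford, D.~Wajc. Near-optimal dynamic rounding of fractional matchings in bipartite graphs. STOC 2024.
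\bibitem{BK23} J.~Blikstad, P.~Kiss. Incremental $(1-\eps)$-approximate dynamic matching in $O(\poly(1/\eps))$ update time. arXiv:2302.08432, 2023.
\bibitem{BT25} J.~Blikstad, T.-W.~Tu. Efficient matroid intersection via a batch-update auction algorithm. SOSA 2025.
\bibitem{BGHKS24} N.~Buchbinder, A.~Gupta, D.~Hathcock, A.~R.~Karlin, S.~Sarkar. Maintaining matroid intersections online. SODA 2024.
\bibitem{CQ16} C.~Chekuri, K.~Quanrud. A fast approximation for maximum weight matroid intersection. SODA 2016.
\bibitem{Che26} J.~Chen. Faster semi-streaming and dynamic approximate maximum weight matchings in general graphs: a unified framework. arXiv:2611.02105, 2026.
\bibitem{CP22} X.~Chen, B.~Peng. On the complexity of dynamic submodular maximization. STOC 2022.
\bibitem{Cun86} W.~H.~Cunningham. Improved bounds for matroid partition and intersection algorithms. SIAM J. Comput. 15, 1986.
\bibitem{DG26} A.~Dudeja, M.~Grilnberger. A weighted-to-unweighted reduction for matroid intersection. arXiv:2602.15702, 2026.
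\bibitem{Edm70} J.~Edmonds. Submodular functions, matroids, and certain polyhedra. In \emph{Combinatorial Structures and Their Applications}, 1970.
\bibitem{FLNRRS02} E.~Fischer, E.~Lehman, I.~Newman, S.~Raskhodnikova, R.~Rubinfeld, A.~Samorodnitsky. Monotonicity testing over general poset domains. STOC 2002.
\bibitem{Fra81} A.~Frank. A weighted matroid intersection algorithm. J. Algorithms 2, 1981.
\bibitem{GK07} N.~Garg, J.~K\"onemann. Faster and simpler algorithms for multicommodity flow and other fractional packing problems. SIAM J. Comput. 37, 2007.
\bibitem{GJS21} P.~Garg, L.~Jordan, O.~Svensson. Semi-streaming algorithms for submodular matroid intersection. IPCO 2021.
\bibitem{GKK12} A.~Goel, M.~Kapralov, S.~Khanna. On the communication and streaming complexity of maximum bipartite matching. SODA 2012.
\bibitem{GLSSS19} F.~Grandoni, S.~Leonardi, P.~Sankowski, C.~Schwiegelshohn, S.~Solomon. $(1+\eps)$-approximate incremental matching in constant deterministic amortized time. SODA 2019.
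\bibitem{Gup14} M.~Gupta. Maintaining approximate maximum matching in an incremental bipartite graph in polylogarithmic update time. FSTTCS 2014.
\bibitem{GP13} M.~Gupta, R.~Peng. Fully dynamic $(1+\eps)$-approximate matchings. FOCS 2013.
\bibitem{Har08} N.~J.~A.~Harvey. Matroid intersection, pointer chasing, and Young's seminormal representation of $S_n$. SODA 2008.
\bibitem{HK26} C.-C.~Huang, Y.~Kobayashi. Auction-based algorithms for matroid intersection: near-linear query complexity and constant-pass semi-streaming. arXiv:2609.38685, 2026.
\bibitem{HS24} C.-C.~Huang, F.~Sellier. Robust sparsification for matroid intersection with applications. SODA 2024.
\bibitem{JJST22} A.~Jambulapati, Y.~Jin, A.~Sidford, K.~Tian. Regularized box-simplex games and dynamic decremental bipartite matching. ICALP 2022.
\bibitem{KS92} B.~Kalyanasundaram, G.~Schnitger. The probabilistic communication complexity of set intersection. SIAM J. Discrete Math. 5, 1992.
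\bibitem{NI92} H.~Nagamochi, T.~Ibaraki. A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. Algorithmica 7, 1992.
\bibitem{Qua24} K.~Quanrud. Adaptive sparsification for matroid intersection. ICALP 2024.
\bibitem{Raz92} A.~A.~Razborov. On the distributional complexity of disjointness. Theoret. Comput. Sci. 106, 1992.
\bibitem{Ter26} T.~Terao. A faster auction algorithm for weighted matroid intersection. arXiv:2610.00920, 2026.
\end{thebibliography}

\appendix
\section{Omitted Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:auction}]
We maintain $p_1,p_2:X\to\mathbb R_{\ge0}$, starting from $p_1=w$ and $p_2=0$. Let $G_i$ be the set chosen by the greedy algorithm in $M_i$. It scans the elements with $p_i>0$ by decreasing $p_i$, with ties broken by a fixed order. Thus $G_i$ has maximum $p_i$-weight among the independent sets of $M_i$. Moreover, $e\in G_i$ if and only if $p_i(e)>0$ and the elements preceding $e$ do not span it.

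While $w(G_1\setminus G_2)>\Delta$, we change every $e\in G_1\setminus G_2$ as follows and then recompute both sets. If $p_1(e)+p_2(e)=w(e)$, we raise $p_2(e)$ by $\delta w(e)$. Otherwise we lower $p_1(e)$ by $\delta w(e)$. At all times
\[0\le p_1\le w\qquad\text{and}\qquad w\le p_1+p_2\le(1+\delta)w.\]

We claim that $G_2\subseteq G_1$ always holds. Initially $G_2$ is empty. Consider one iteration and an element $e$ of the new $G_2$.
\begin{itemize}
\item If $p_2(e)$ was raised, then $e$ was in the old $G_1$, and $p_1(e)$ did not change.
\item If $p_2(e)$ was not raised, then $e$ only gained predecessors in the second order. So it was in the old $G_2$, hence in the old $G_1$, and again $p_1(e)$ did not change.
\end{itemize}
In both cases $e$ only lost predecessors in the first order. So $e$ is in the new $G_1$, which proves the claim.

When the loop stops we return $S=G_2$, which is independent in both matroids. Every common independent set $O\subseteq X$ satisfies
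\[w(O)\le p_1(O)+p_2(O)\le p_1(G_1)+p_2(G_2)\le(1+\delta)w(S)+w(G_1\setminus G_2)\le(1+\delta)w(S)+\Delta.\]

After $2/\delta$ changes an element has $p_1(e)=0$, and it is never changed again. Each iteration changes elements of total weight more than $\Delta$. So there are at most $2w(X)/(\delta\Delta)$ iterations, and each computation of $G_1$ and $G_2$ takes at most $2|X|$ queries.
\end{proof}

\end{document}
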